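# Mixed Packing–Covering LPs: Tight Bounds under Restricting Updates, and an Accelerated Static Solver

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic algorithm that maintains a $(1+\varepsilon)$-approximate solution of any mixed packing–covering LP of size $N$ under $T$ restricting updates, in total time $\tilde O(N/\varepsilon^2+T)$. This solves an open problem of Bhattacharya, Kiss and Saranurak. The algorithm also handles linear inequalities with coefficients of arbitrary sign, up to componentwise relative error. We prove unconditionally that $\tilde\Omega(N/\varepsilon^2)$ time is necessary to maintain an explicit solution.

We then show that the static problem is easier. It can be solved deterministically with $\tilde O(N/\varepsilon)$ work and $\tilde O(1/\varepsilon)$ depth, a rate previously known only for pure packing and pure covering.

As an application, we maintain a $(2+\varepsilon)$-approximate schedule on unrelated machines under job arrivals, edge deletions and size increases, with polylogarithmic amortized update time.

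## 1. Introduction

A *mixed packing–covering LP* asks for $x\ge0$ with $Px\le p$ and $Cx\ge c$, where all data are nonnegative. For $\varepsilon\in(0,1)$, an *$\varepsilon$-solution* is a vector $x\ge 0$ with
$$Px\le(1+\varepsilon)p,\qquad Cx\ge c .$$
A *restricting update* does one of the following:

- adds a row;
- adds a variable with a zero column;
- increases an entry of $P$ or $c$;
- decreases an entry of $C$ or $p$.

Edge deletions and job insertions in load balancing are sequences of such updates.

The *size* $N$ counts the rows, the columns, and the matrix positions that are ever nonzero. In dynamic instances, $p>0$ and all nonzero data lie in $[1/W,W]$. The notation $\tilde O$ hides powers of $\log(NW/\varepsilon)$. Running times count operations on real numbers, including $\exp$ and $\ln$.

### 1.1 Previous results

**Dynamic.** Bhattacharya, Kiss and Saranurak [BKS23] obtained total time $\tilde O(N/\varepsilon^3+T/\varepsilon)$ for partially dynamic pure packing and pure covering LPs, and for mixed LPs under *relaxing* updates. They left mixed LPs under restricting updates open.

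Bernstein, Bhattacharya, Kiss and Saranurak [BBKS26] recently solved one special case, which they describe as a first step toward that problem. The case is load balancing in which a job has the same size on all of its machines. They take $\tilde O(N/\varepsilon^4)$ time per target load, and round to a $(2+\varepsilon)$-approximate integral assignment. For general mixed LPs we know of no earlier bound better than recomputing after each update.

**Static.** The best width-independent nearly linear time bound we know for mixed LPs is Young's $\tilde O(N/\varepsilon^2)$ [You14]. Mahoney, Rao, Wang and Zhang [MRWZ16] obtained depth $\tilde O(1/\varepsilon^3)$. Boob, Sawlani and Wang [BSW19] obtained time $\tilde O(Nw/\varepsilon)$, where $w$ is the largest number of nonzeros in a row.

For *pure* packing and covering, time $\tilde O(N/\varepsilon)$ is due to [AO19, WRM16]. Diakonikolas and Kornowski [DK26] recently obtained depth $\tilde O(1/\varepsilon)$ for the pure problems. They showed that this rate is optimal for deterministic algorithms that use only matrix–vector products. They also note that no existing algorithm for mixed LPs has depth scaling better than $1/\varepsilon^2$.

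### 1.2 New results

**Theorem 1.** There is a deterministic algorithm that, under $T$ restricting updates, explicitly maintains an $\varepsilon$-solution of a mixed packing–covering LP until it correctly reports that the LP is infeasible. Its total time is
$$O\big((N\varepsilon^{-2}\log(NW/\varepsilon)+T)\log N\big).$$

Theorem 1 follows from a result about arbitrary systems $Ax\le b$. Here a restricting update adds a row, adds a zero column, increases an entry of $A$, or decreases an entry of $b$. Let $|A|$ be the entrywise absolute value of $A$.

**Theorem 2.** Fix $0<L<U$ with $\Lambda:=\ln(U/L)\ge1$. Let $Ax\le b$ have real coefficients of arbitrary sign and undergo $T$ restricting updates. There is a deterministic algorithm that, after each update, either

- holds $x\in[L,U]^n$ with $Ax-b\le\varepsilon|A|x$, or
- halts with $y\ge0$ such that $y^\top(Az-b)>0$ for all $z\in[L,U]^n$.

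Its total time is $O((N\Lambda/\varepsilon^2+T)\log N)$.

Theorem 1 is optimal up to logarithmic factors.

**Theorem 3.** Let $\varepsilon$ be sufficiently small and $N\ge\varepsilon^{-4}$. There is a distribution over sequences of row insertions into a mixed LP, of size $O(N)$ and with $W\le\varepsilon^{-2}$, with the following property. For every algorithm, randomized or not, with probability at least $0.9$ the LP stays feasible, and the algorithm either fails at some point to hold an $\varepsilon$-solution or changes coordinates of its solution
$$\Omega\!\left(\frac{N}{\varepsilon^2\log^4(1/\varepsilon)}\right)$$
times.

In *scheduling on unrelated machines*, job $j$ has size $p_{ij}\in[1,W]\cup\{\infty\}$ on machine $i$, and the goal is to minimize the maximum load. We assume that each job always has some finite size. Here $N$ counts the jobs, the machines, and the pairs whose size is ever finite.

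**Theorem 4.** Under $T$ job arrivals and size increases, including increases to $\infty$, one can maintain a $(2+\varepsilon)$-approximate integral schedule in expected total time $(N+T)\cdot\mathrm{poly}(\log(NW)/\varepsilon)$. The schedule is always correct, and the time bound holds against an adaptive adversary.

Our last result shows that the second factor of $1/\varepsilon$ in Theorem 3 is caused by the updates.

**Theorem 5.** There is a deterministic algorithm that finds an $\varepsilon$-solution of a mixed packing–covering LP or correctly reports infeasibility. It uses $N\varepsilon^{-1}\,\mathrm{polylog}(N/\varepsilon)$ work and $\varepsilon^{-1}\,\mathrm{polylog}(N/\varepsilon)$ depth, regardless of the magnitudes of the coefficients.

### 1.3 Ideas and credit

Like [BKS23, BBKS26], our dynamic algorithm repeatedly repairs a violated constraint. Those papers use multiplicative weights. We use the logarithmic barrier $-\sum_j w_j\ln x_j$, where **the weight $w_j$ is the time it takes to change $x_j$**, namely the number of nonzeros in column $j$. With this choice, the potential that proves convergence also pays for the running time. Row-by-row methods for this barrier are classical [Bre67, CZ97], and our lazy bookkeeping is in the spirit of [You14].

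The rounding in Theorem 4 combines the load bound of Shmoys and Tardos [ST93] with the random augmenting walks of [GKK13, BBKS26].

The static solver uses a joint primal–dual regularizer, following Sherman [She17] and [BSW19], and an extrapolation step in the style of [CP11]. It takes logarithms of the covering rows, as does [DK26]. The main new step is a high-accuracy parallel solver for the resulting non-separable subproblem. Its analysis adapts the time-interval argument of Awerbuch and Khandekar [AK09].

Apart from standard calculus and concentration inequalities, the only outside result we use is the Vapnik–Chervonenkis theorem. Notation is local to each section.

## 2. The dynamic algorithm

### 2.1 Description

Put $\delta=\varepsilon/6$, and let $a_i$ denote row $i$ of $A$. Row $i$ is *violated* if
$$a_i\cdot x-b_i>\varepsilon\,|a_i|\cdot x .$$
We start from the empty system and insert the initial instance by updates.

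Each row $i$ has a *clock* $y_i$, initially $0$. Each variable $j$ has:

- an integer *weight* $w_j\ge1$, which is at least the number of nonzeros in column $j$;
- a *price* $s_j$;
- an output value $x_j$, which is a lazily updated copy of $w_j/s_j$;
- a counter $k_j$.

To *push* row $i$ by $\Delta\ge0$ means to add $\Delta$ to $y_i$ and to add $a_{ij}\Delta$ to every $s_j$. Each nonzero entry $(i,j)$ has a *timer*. It expires when $y_i$ has advanced by $\delta/(|a_{ij}|x_j)$ since the timer was last started.

There are two subroutines.

- **Refresh$(j)$.** Move $s_j$ to the nearest point of $[w_j/U,\,w_j/L]$. Set $x_j=w_j/s_j$ and $k_j=0$. Start all timers in column $j$ afresh.
- **Tick$(i,j)$.** Start the timer of $(i,j)$ afresh, or discard it if $a_{ij}=0$. Increment $k_j$. If $k_j=w_j$, call Refresh$(j)$.

Let $I$ be the sum of all values assigned to weights so far. Let $Q$ be a global counter, initially $0$. An update is handled as follows.

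1. For a new variable $j$, set $w_j=1$ and $s_j=1/U$, and call Refresh$(j)$.
2. Process each coefficient $a_{ij}$ that the update sets, including the nonzeros of a new row. If column $j$ now has more than $w_j$ nonzeros, double $w_j$, set $s_j=w_j/U$, and call Refresh$(j)$. Otherwise call Tick$(i,j)$.
3. While some row $i$ is violated, push it until one of its timers $(i,j)$ expires, call Tick$(i,j)$, and increment $Q$. If $Q>12\Lambda I/\varepsilon^2$, halt and output $y$.

If a violated row has no nonzeros, then $b_i<0$, and we halt with the $i$-th unit vector.

Whenever step 3 ends without halting, $x$ has the property required by Theorem 2. Note that $a_{ij}$ and $x_j$ are constant during each run of the timer of $(i,j)$.

### 2.2 Analysis

**Lemma 6.** Throughout every push, $s_j>0$ and $|w_j/s_j-x_j|\le\frac\varepsilon2x_j$ for all $j$.

*Proof.* Just after the last refresh of $j$ we had $s_j=w_j/x_j$. That refresh started at most $w_j$ timers in column $j$, and fewer than $w_j$ have been started since. During one run of the timer of $(i,j)$, pushes of row $i$ change $s_j$ by at most $\delta/x_j$. Hence
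$$|s_j-w_j/x_j|\le2\delta w_j/x_j .$$
This gives $s_j>0$ and $|w_j/s_j-x_j|\le\frac{2\delta}{1-2\delta}x_j\le\frac\varepsilon2x_j$. ∎

**Lemma 7.** At any time, the current system satisfies
$$y^\top(Az-b)\ \ge\ \varepsilon^2Q/12-\Lambda I\qquad\text{for all }z\in[L,U]^n .$$

*Proof.* Fix $z$, and let $h(\rho)=\rho-1-\ln\rho\ge0$. We follow the potential
$$\Phi=\sum_j w_j\,h(s_jz_j/w_j)\ \ge 0$$
from the start of the execution. The sum is over the variables that exist at each moment.

When a weight is assigned, the argument of $h$ becomes $z_j/U\in[L/U,1]$, so $\Phi$ grows by at most $w_j\Lambda$. These events contribute at most $\Lambda I$ in total.

A refresh does not increase $\Phi$. Indeed, the $j$-th term is convex in $s_j$, and its minimizer $w_j/z_j$ lies in $[w_j/U,w_j/L]$.

Now consider a push of row $i$ at a moment when that row reads $a\cdot x\le b'$. By Lemma 6 and because the row is violated,
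$$\frac{d\Phi}{dy_i}=\sum_ja_j\Big(z_j-\frac{w_j}{s_j}\Big)\le a\cdot z-a\cdot x+\frac\varepsilon2|a|\cdot x\le(a\cdot z-b')-\frac\varepsilon2|a|\cdot x .$$
The updates are restricting and $z\ge0$, so $a\cdot z-b'$ is at most the current value of $a_i\cdot z-b_i$. Integrating over all pushes gives
$$0\le\Phi\le\Lambda I+y^\top(Az-b)-\frac\varepsilon2\sum_{\text{pushes}}\Delta\;|a|\cdot x .$$
Each timer run that reaches expiry contributes exactly $\delta$ to the last sum, through the term of its own entry. These contributions are disjoint, so the sum is at least $\delta Q$. ∎

**Proof of Theorem 2.** Lemma 7 shows that the output at a halt is correct. It remains to bound the time.

If column $j$ has $d_j$ positions that are ever nonzero, then the values assigned to $w_j$ sum to at most $\max(1,4d_j)$. So $I\le4N$, and
$$Q\le48N\Lambda/\varepsilon^2+1 .$$

We store the prices implicitly, as $s_j=\tilde s_j+\sum_ia_{ij}(y_i-\tau_{ij})$, where $\tau_{ij}$ is the value of $y_i$ when the timer of $(i,j)$ was started. When a timer run ends, its term is moved into $\tilde s_j$. Each row keeps its expiry times in a heap. We also store $a_i\cdot x$ and $|a_i|\cdot x$ for every row, and a list of the violated rows.

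A push or a tick then takes $O(\log N)$ time, not counting refreshes. Refresh$(j)$ takes $O(w_j\log N)$ time. We charge this either to the $w_j$ ticks that caused it or to the weight just assigned. There are at most $Q+T+N$ ticks, so the total time is $O((Q+T+N)\log N)$. ∎

**Proof of Theorem 1.** Suppose first that $N$ is known. Put $\varepsilon'=\varepsilon/5$, $U=W^2$ and $L=\varepsilon'/(NW^2)$. Apply Theorem 2 with accuracy $\varepsilon'$ to
$$Px\le(1+\varepsilon')p,\qquad -Cx\le-c .$$

Suppose the mixed LP has a feasible point. Lowering its coordinates to at most $W^2$ keeps it feasible, since one variable of value $W^2$ satisfies every covering row that contains it. Raising its coordinates to at least $L$ adds at most $NWL\le\varepsilon'p_i$ to packing row $i$. The displayed system therefore has a solution in $[L,U]^n$. So the algorithm halts only when the mixed LP is infeasible.

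Until then, $(1-\varepsilon')Px\le(1+\varepsilon')p$ and $(1+\varepsilon')Cx\ge c$. Since $(1+\varepsilon')^2/(1-\varepsilon')\le1+\varepsilon$, the vector $(1+\varepsilon')x$ is an $\varepsilon$-solution.

If $N$ is unknown, we double an estimate of it and restart whenever the estimate is exceeded. The extra costs form a geometric series. ∎

## 3. The lower bound

We now prove Theorem 3. Let $\ell=\lceil\log_2(1/\varepsilon)\rceil$ and $\theta=128\varepsilon\ell$. Let $d$ be the largest power of two with $d\le1/(8\theta^2\ell)$. Then $d=\Theta(\varepsilon^{-2}\ell^{-3})$ and $\sum_{r\le d}1/r\le2\ell$.

The plan is to force $\Omega(d)$ movements of a vector in $[-1,1]^d$, and to make each movement change many variables.

**Encoding equations.** A *signed variable* $s$ consists of two LP variables with $s^++s^-=1$. Its value is $s=s^+-s^-$. Every equality is imposed as one packing row and one covering row.

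Consider an equation $\sum_l\alpha_ls_l=b$ with $S:=\sum_l|\alpha_l|\le2$ and $|b|\le S/2$. We encode it as
$$\sum_l|\alpha_l|\,s_l^{\operatorname{sign}\alpha_l}=(S+b)/2 .$$
Any exact solution of such equations with values in $[-1,1]$ gives a feasible point of the LP. In an $\varepsilon$-solution we have $s^\pm-(1\pm s)/2\in[0,\varepsilon/2]$. It follows that every encoded equation holds up to additive error $4\varepsilon$.

**Linear forms that detect movement.** For $k\in\{1,2,4,\dots,d\}$, a *random $k$-form* is
$$a(s)=\frac1k\sum_{l=1}^k\pm s_{j_l},$$
with independent uniform signs and independent uniform indices $j_l\in[d]$.

Let $v\in\mathbb R^d$ satisfy $\|v\|_1\ge\theta d/2$. We claim that for some $k$, a random $k$-form has $|a(v)|>16\varepsilon$ with probability at least $0.31$.

Let $v_{(r)}$ be the $r$-th largest absolute value of a coordinate of $v$. By the harmonic-sum bound, some $r$ satisfies $r\,v_{(r)}\ge\|v\|_1/(2\ell)$. Choose $k$ with $d/r\le k<2d/r$. With probability at least $1-1/e$, some index $j_l$ is among the $r$ largest coordinates. Fix everything except the sign of the first such term. For at least one of its two signs,
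$$|a(v)|\ge\frac{v_{(r)}}k>\frac{r\,v_{(r)}}{2d}\ge\frac{\theta}{8\ell}=16\varepsilon .$$
This proves the claim.

For each $v$, the set $\{a:|a(v)|>16\varepsilon\}$ is a union of two halfspaces. These sets therefore have VC dimension $O(d)$. The Vapnik–Chervonenkis theorem [VC71] then gives, for each $k$, a list of $q=O(d)$ forms whose empirical frequencies approximate the probabilities of all these sets within $0.06$. Fix these lists. We obtain:

> $(\ast)$ If $\|v\|_1\ge\theta d/2$, then at least $q/4$ listed forms have $|a(v)|>16\varepsilon$.

**The instance.** Create signed variables $s_1,\dots,s_d$. For each listed form $a$, create a signed variable $g$ with the equation $g=a(s)$. Also create $\lceil N/(q\ell)\rceil$ *copies* $g'$, each with the equation $g'=g$. In an $\varepsilon$-solution, every copy is within $8\varepsilon$ of $a(s)$.

Let $h_1,\dots,h_d$ be the rows of a $\pm1$ Hadamard matrix, and let $\sigma_1,\dots,\sigma_d$ be independent uniform signs. In round $t$, insert the equation
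$$\langle h_t,s\rangle/d=\theta\sigma_t .$$
There are at most $2\ell$ values of $k$, so the total size is $O(d^2+N)=O(N)$. All nonzero data lie in $[\varepsilon^2,1]$.

The point $s^*=\theta\sum_t\sigma_th_t$ satisfies the equations of all rounds. By Hoeffding's inequality,
$$\Pr[\|s^*\|_\infty>1]\le2d\,e^{-1/(2\theta^2d)}\le2\varepsilon^2 .$$
Outside this event, the LP stays feasible.

**Counting changes.** Call round $t$ *surprising* if the vector $s$ held just before it has $\sigma_t\langle h_t,s\rangle\le0$. Conditioned on the past, this has probability at least $1/2$. So at least $d/4$ rounds are surprising, except with probability $e^{-d/8}$.

Suppose the algorithm always holds an $\varepsilon$-solution. After a surprising round, its new vector $s'$ satisfies $\sigma_t\langle h_t,s'\rangle/d\ge\theta-4\varepsilon\ge\theta/2$. Hence $\|s'-s\|_1\ge\theta d/2$. By $(\ast)$, at least $q/4$ forms move by more than $16\varepsilon$, and all their copies must change. The total number of changes is at least
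$$\frac d4\cdot\frac q4\cdot\frac N{q\ell}=\Omega\!\left(\frac N{\varepsilon^2\ell^4}\right).$$
This proves Theorem 3. ∎

## 4. Scheduling on unrelated machines

We prove Theorem 4 with ratio $2+O(\varepsilon)$ for $\varepsilon\le1/3$, which suffices after rescaling $\varepsilon$.

**The fractional solution.** Round all sizes up to powers $q_k=(1+\varepsilon)^k$. Keep a target $\Gamma=q_K$, starting from $K=0$. A pair $(i,j)$ is *allowed* if $p_{ij}\le\Gamma$. Apply Theorem 1 to the following LP, which has a variable for each allowed pair:
$$\sum_{i:\,(i,j)\text{ allowed}}x_{ij}\ge1,\qquad\sum_ix_{ij}\le1,\qquad\sum_jp_{ij}x_{ij}\le\Gamma .$$
When a pair stops being allowed, we set its covering coefficient to zero and leave its other coefficients unchanged. All updates are then restricting.

If the LP is reported infeasible, the rounded instance has optimum greater than $\Gamma$. We then increment $K$ and restart. Thus $\Gamma\le(1+\varepsilon)^2\mathrm{OPT}$ at all times, and $K=O(\varepsilon^{-1}\log(NW))$.

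Put $f_{ij}=(1+\varepsilon)x_{ij}$ on allowed pairs, and $f_{ij}=0$ otherwise. Then
$$1+\varepsilon\le\sum_if_{ij}\le2,\qquad\sum_jp_{ij}f_{ij}\le(1+\varepsilon)^2\Gamma .$$

**The invariant.** Build a network with a path
$$(i,K)\to(i,K-1)\to\dots\to(i,0)\to\text{sink}$$
for each machine $i$. Add an arc $j\to(i,k)$ for each allowed pair with $p_{ij}=q_k$. The vector $f$ extends uniquely to a flow in this network. Our partial assignment of jobs likewise extends to an integral flow $\mu$.

We maintain $\mu_e\le\lceil f_e\rceil$ on all path arcs. Let $e(i,k)$ be the arc leaving $(i,k)$, and put $q_{-1}=0$. The load of machine $i$ is then
$$\sum_k(q_k-q_{k-1})\mu_{e(i,k)}\le\sum_k(q_k-q_{k-1})(f_{e(i,k)}+1)=\sum_jp_{ij}f_{ij}+\Gamma ,$$
which is at most $(2+O(\varepsilon))\mathrm{OPT}$.

Whenever $f_{ij}$ or $p_{ij}$ changes, we unassign $j$ and then the two largest jobs on machine $i$, as far as they exist. On the path of $i$, each $f_e$ falls by at most $2$, and each $\mu_e$ becomes at most $\max(0,\mu_e-2)$. So the invariant is preserved. Once all changes caused by an update are processed, we assign the unassigned jobs one at a time.

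**Assigning a job.** Give each arc the weight $|f_e-\mu_e|$. Direct it forward if $f_e>\mu_e$ and backward if $f_e<\mu_e$. At each path node, the incoming and outgoing weights are equal. At each job $v$ we have $\mathrm{out}(v)-\mathrm{in}(v)\ge\varepsilon$ and $\mathrm{out}(v)\le2$, so
$$\mathrm{in}(v)\le(1-\varepsilon/2)\,\mathrm{out}(v).$$

From an unassigned job, run the weighted random walk until it reaches the sink. Erase its loops and augment $\mu$ along the resulting path. A forward arc has $\mu_e+1\le\lceil f_e\rceil$, and a backward arc has $\mu_e\ge1$. So the augmentation assigns one more job and preserves the invariant.

We claim that the walk's $t$-th visit to a job is at $v$ with probability at most $(1-\varepsilon/2)^t\,\mathrm{out}(v)$. For $t=0$ this holds because the starting job has outgoing weight at least $1$.

Assume the claim for $t$. Until its next visit to a job, the walk stays on one machine's path, and any orientation of a path is acyclic. By induction along a topological order, using the balance at path nodes, this part of the walk uses each arc $e$ with probability at most $(1-\varepsilon/2)^t|f_e-\mu_e|$. It therefore arrives at $v$ with probability at most $(1-\varepsilon/2)^t\,\mathrm{in}(v)$. This proves the claim for $t+1$.

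**Running time.** By the claim, the walk makes $O(\varepsilon^{-1}\log N)$ visits to jobs in expectation. Each visit is followed by $O(K+1)$ steps. Each step takes $O(\log N)$ time if every node stores its outgoing weights in a balanced tree. This bound holds from every state and uses fresh randomness, so it holds against an adaptive adversary.

Each change of $f_{ij}$ or $p_{ij}$ affects $O(K+1)$ arcs and unassigns at most three jobs. For each target, Theorem 1 bounds the number of such changes. Summing over the targets proves Theorem 4. ∎

## 5. The static solver

### 5.1 Setup

Let $M=\max\{N/\varepsilon,M_0\}$, where $M_0$ is a large absolute constant. Put
$$\lambda=\ln M,\qquad\gamma=1/\lambda,\qquad\beta=\lambda^3,\qquad\eta=\lambda^{-5}.$$
Constants in $O(\cdot)$ and $\Omega(\cdot)$ do not depend on $M_0$. We may therefore treat any quantity that is $O(1/\lambda)$ as being as small as we need.

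We first normalize the LP.

1. Fix to zero the variables that occur in a row with $p_i=0$. Drop the rows with right-hand side zero, and scale the other right-hand sides to $1$.
2. If a variable occurs in no packing row, give it a large value and drop it, together with the covering rows that contain it.
3. Scale each column so that $\max_iP_{ij}=1$. Every feasible point now lies in $[0,1]^n$.
4. Report infeasibility if the entries of some covering row sum to less than $1$.
5. Replace each $C_{ij}$ by $\min(C_{ij},M)$.

Let $m$ be the number of remaining rows, and let $X=[1/M,1]^n$. For $x\in X$ we have $1/e\le x_j^\gamma\le1$ and $1/M\le C_ix\le M^2$. Each row $i$ gets two convex functions $f_i$ and $R_i$:

| Row type | $f_i(x)$ | $R_i(x)$ | $\pi_{ij}(x):=x_j\lvert\partial_jR_i(x)\rvert$ |
|---|---|---|---|
| packing | $P_ix-1-\varepsilon$ | $\sum_jP_{ij}x_j^{1+\gamma}$ | $(1+\gamma)P_{ij}x_j^{1+\gamma}$ |
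| covering | $-\ln(C_ix)$ | $-\ln\sum_jC_{ij}x_j^{1-\gamma}$ | $(1-\gamma)e^{R_i(x)}C_{ij}x_j^{1-\gamma}$ |

If the LP is feasible, raise the coordinates of a feasible point to at least $1/M$. This gives $x^*\in X$ with $f(x^*)\le0$. Under this assumption we will find $\bar x\in X$ with $f_i(\bar x)\le\varepsilon$ for all $i$. Then $e^\varepsilon\bar x$ is an $O(\varepsilon)$-solution, which suffices. If the computed $\bar x$ fails this test, we report infeasibility.

All iterates will lie in the convex set
$$X'=\{x\in X: R_i(x)\le7\lambda\text{ for all packing rows }i\}.$$
This set contains $x^*$ and the starting point $x_0:=(1/M,\dots,1/M)$.

**Lemma 8.** Fix a row $i$, points $x,x'\in X'$, and a vector $v\in\mathbb R^n$. Evaluate $\pi_{ij}$ and all derivatives at $x$. Put
$$t_j=\frac{v_j}{x_j},\qquad\rho_j=\frac{x_j'}{x_j},\qquad\varphi(\rho)=\frac{(\rho-1)^2}{\rho+1},$$
and let $D=R_i(x')-R_i(x)-\nabla R_i\cdot(x'-x)$. Then:

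- **(a)** $|f_i(x)|$, $|R_i(x)|$ and $\sum_j\pi_{ij}$ are $O(\lambda)$.
- **(b)** $\gamma\sum_j\pi_{ij}t_j^2\le\nabla^2R_i[v,v]\le2\sum_j\pi_{ij}t_j^2$. This part holds on all of $X$.
- **(c)** Each of $(\nabla R_i\cdot v)^2$, $(\nabla f_i\cdot v)^2$ and $\nabla^2f_i[v,v]$ is at most $O(\lambda^2)\nabla^2R_i[v,v]$.
- **(d)** $D\ge\frac\gamma6\sum_j\pi_{ij}\varphi(\rho_j)$.
- **(e)** $(R_i(x')-R_i(x))^2\le O(\lambda^2)D$.

*Proof.* (a) For a packing row, $P_ix\le eR_i(x)$ and $\sum_j\pi_{ij}=(1+\gamma)R_i(x)$. For a covering row, $|f_i|\le2\lambda$, $|R_i-f_i|\le1$ and $\sum_j\pi_{ij}=1-\gamma$.

(b) For a packing row, the second derivative is $\gamma\sum_j\pi_{ij}t_j^2$. For a covering row there is an additional term $(\sum_j\pi_{ij}t_j)^2$, which is at most $\sum_j\pi_{ij}t_j^2$.

(c) We have $x_j|\partial_jf_i|\le3\pi_{ij}$. The first two bounds follow from Cauchy–Schwarz, (a) and (b). Finally, $\nabla^2f_i[v,v]$ is either $0$ or $(\nabla f_i\cdot v)^2$.

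(d) Let $\rho\in[1/M,M]$. Every $u$ between $1$ and $\rho$ has $u^{\pm\gamma-1}\ge1/(e(1+\rho))$. Taylor's theorem gives
$$\rho^{1+\gamma}-1-(1+\gamma)(\rho-1)\ \ge\ (1+\gamma)\,\gamma\,\varphi(\rho)/6,$$
$$1-\rho^{1-\gamma}+(1-\gamma)(\rho-1)\ \ge\ (1-\gamma)\,\gamma\,\varphi(\rho)/6 .$$
The first inequality proves (d) for packing rows. For covering rows, use the second together with
$$R_i(x')-R_i(x)=-\ln\sum_j\frac{\pi_{ij}}{1-\gamma}\rho_j^{1-\gamma}\ \ge\ \sum_j\frac{\pi_{ij}}{1-\gamma}\big(1-\rho_j^{1-\gamma}\big).$$

(e) We have $|\rho-1|\le\varphi(\rho)+\sqrt{2\varphi(\rho)}$. By Cauchy–Schwarz, (a) and (d),
$$|R_i(x')-R_i(x)|\le D+\sum_j\pi_{ij}|\rho_j-1|\le O(\lambda)(D+\sqrt D).$$
This proves (e) when $D\le1$. When $D>1$, part (e) follows from (a). ∎

**The regularizer.** For $z=(x,y)\in X\times[0,1]^m$, define
$$r_0(z)=\sum_iy_iR_i(x)+\beta\sum_iE(y_i)+B(x),$$
where
$$E(y)=y\ln(my)-y+\frac1m\ \ge0,\qquad B(x)=\frac1m\sum_{i\text{ packing}}e^{R_i(x)} .$$
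The convex term $B$ keeps the iterates inside $X'$.

An *iteration* consists of $O(1)$ products with $P$, $C$ and their transposes, together with coordinatewise operations. It takes $O(N)$ work and $O(\log N)$ depth.

**Proposition 9.** Let $H(z)=r_0(z)+\langle\ell,x\rangle-\langle b,y\rangle$, where $\|\ell\|_\infty\le M^4$ and $b\in\mathbb R^m$. In $O(\lambda^{16})$ iterations one can find $z=(x,y)$ such that $x\in X'$,
$$y_i=\min\{1,\ m^{-1}e^{(b_i-R_i(x))/\beta}\}\quad\text{for all }i,$$
and $\langle\nabla H(z),z'-z\rangle\ge-M^{-2}$ for all $z'\in X\times[0,1]^m$.

We prove this in Section 5.3.

### 5.2 The outer loop

Define
$$r(z)=r_0(z)-\eta\langle y,f(x)\rangle,\qquad V(z,z')=r(z')-r(z)-\langle\nabla r(z),z'-z\rangle .$$

**Lemma 10.** For $z,z'\in X'\times[0,1]^m$ with $y>0$,
$$V(z,z')\ \ge\ \Omega(\lambda^{-4})\sum_i(y_i+y_i')\big(f_i(x')-f_i(x)\big)^2+\frac\beta4\sum_i\frac{(y_i'-y_i)^2}{y_i+y_i'} .$$

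*Proof.* Since $B$ is convex, the second derivative of $r$ in a direction $(v,w)$ is at least
$$\sum_i\Big(y_i\nabla^2(R_i-\eta f_i)[v,v]+2w_i\,\nabla(R_i-\eta f_i)\cdot v+\frac{\beta w_i^2}{y_i}\Big).$$
The middle term is at least $-\frac{\beta w_i^2}{2y_i}-\frac{2y_i}\beta(\nabla(R_i-\eta f_i)\cdot v)^2$. By Lemma 8(c), the sum is therefore at least
$$\sum_i\Big(\frac{y_i}2\nabla^2R_i[v,v]+\frac{\beta w_i^2}{2y_i}\Big)\ \ge\ \sum_i\Big(\Omega(\lambda^{-2})\,y_i(\nabla f_i\cdot v)^2+\frac{\beta w_i^2}{2y_i}\Big).$$

Take $(v,w)=z'-z$, and put $\Delta=f_i(x')-f_i(x)$. At every point of the segment from $x$ to $x'$ we have $|\nabla f_i\cdot v|\ge\Omega(1/\lambda)|\Delta|$. For a packing row this is clear, since $f_i$ is affine. For a covering row,
$$|\nabla f_i\cdot v|\ge\frac{|C_ix'-C_ix|}{\max(C_ix,C_ix')}=1-e^{-|\Delta|}\ge\frac{|\Delta|}{1+|\Delta|},$$
and $|\Delta|=O(\lambda)$.

Now $V(z,z')$ is the integral over $s\in[0,1]$ of $1-s$ times the second derivative at $z+s(z'-z)$. At that point the $i$-th $y$-coordinate is at most $y_i+y_i'$. Its integral against $1-s$ is $y_i/3+y_i'/6$. The lemma follows. ∎

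**The algorithm.** Define
$$G(z)=\eta\Big(\sum_iy_i\nabla f_i(x),\ -f(x)\Big).$$
Let $K=\Theta(\lambda^9/\varepsilon)$, with a sufficiently large constant, and set $\theta_0=0$. For $t=1,\dots,K$, obtain $z_t=(x_t,y_t)$ by applying Proposition 9 to
$$H_t(z)=r_0(z)+\langle\theta_{t-1},z\rangle-2\eta\langle y,f(x_{t-1})\rangle,$$
and set $\theta_t=\theta_{t-1}+G(z_t)$. Output $\bar x=\frac1K\sum_{t=1}^Kx_t$.

The condition $\|\ell\|_\infty\le M^4$ holds because $K\le M^2$, $m\le M$ and $|\partial_jf_i|\le M$. The total number of iterations is $O(\lambda^{25}/\varepsilon)$.

**Proof of Theorem 5.** Assume the LP is feasible, and fix a row $k$. We show that $f_k(\bar x)\le\varepsilon$.

Let $z^*=(x^*,y^*)$, where $y^*$ is the $k$-th unit vector. Write
$$z_{K+1}=z^*,\qquad V_t=V(z_t,z_{t+1}),\qquad \Delta_t=f(x_t)-f(x_{t-1}).$$
Direct differentiation gives
$$\nabla H_t(z_t)=\nabla r(z_t)+\theta_t+(0,\,2\eta\Delta_t).$$
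Put $\Psi_t=r(z_t)+\langle\theta_{t-1},z_t\rangle$ and $e_t=2\eta\langle\Delta_t,y_{t+1}-y_t\rangle$. The guarantee of Proposition 9 at $z'=z_{t+1}$ reads
$$\Psi_{t+1}-\Psi_t\ \ge\ \langle G(z_t),z_t\rangle+V_t-e_t-M^{-2}.$$
Summing over $t$ gives
$$\sum_{t=1}^K\langle G(z_t),z_t-z^*\rangle\le r(z^*)-r(z_1)+\sum_{t=1}^K(e_t-V_t)+KM^{-2}.\tag{1}$$

We next bound $e_t$. For scalars $y>0$ and $y'\ge0$, let $S=y+y'$. Then
$$S\le4y+4(y'-y)^2/S ,$$
as one sees by treating $y'\le3y$ and $y'>3y$ separately. Hence, for any real $\Delta$,
$$2|\Delta|\,|y'-y|\le S\Delta^2+\frac{(y'-y)^2}S\le4y\Delta^2+(4\Delta^2+1)\frac{(y'-y)^2}S .$$
Apply this to each row, using $|\Delta_{t,i}|=O(\lambda)$ and Lemma 10. We get
$$e_t\le4\eta\sum_iy_{t,i}\Delta_{t,i}^2+V_t/2 .$$

For $t\ge2$, the first term is at most $V_{t-1}/2$, by Lemma 10 and $\eta=\lambda^{-5}$. For $t=1$, the formula in Proposition 9 gives $y_{1,i}\le e/m$, so the first term is at most $1$. Therefore $\sum_t(e_t-V_t)\le1$.

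The bound $y_{1,i}\le e/m$ also gives $r(z_1)\ge-O(\lambda)$. Moreover $r(z^*)=O(\beta\lambda)=O(\lambda^4)$. Finally, by convexity and $f(x^*)\le0$,
$$\langle G(z_t),z_t-z^*\rangle\ge\eta\big(f_k(x_t)-\langle y_t,f(x^*)\rangle\big)\ge\eta f_k(x_t).$$
Substituting into (1) and using the convexity of $f_k$ gives
$$f_k(\bar x)\le O(\lambda^9)/K+\lambda^5M^{-2}\le\varepsilon .$$
This proves Theorem 5, given Proposition 9. ∎

### 5.3 Proof of Proposition 9

**Eliminating $y$.** For fixed $x$, the vector $y$ in the statement is the exact minimizer of $H(x,\cdot)$. The minimum value is
$$F(x)=\langle\ell,x\rangle+\sum_i\psi_i(R_i(x)),$$
where
$$\psi_i(\alpha)=\min_{0\le y\le1}\{y(\alpha-b_i)+\beta E(y)\}+\mathbf 1[i\text{ packing}]\,\frac{e^\alpha}m .$$
Its derivative is
$$\psi_i'(\alpha)=\min\{1,\ m^{-1}e^{(b_i-\alpha)/\beta}\}+\mathbf 1[i\text{ packing}]\,\frac{e^\alpha}m .$$
Thus $\psi_i'>0$, and **all slopes of $\ln\psi_i'$ lie in $[-1/\beta,\,1]$**.

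Also $\nabla F(x)=\nabla_xH(x,y)$. It therefore suffices to find $x\in X'$ with $\langle\nabla F(x),x'-x\rangle\ge-M^{-2}$ for all $x'\in X$.

The first term of $\psi_i$ is $1$-Lipschitz, each $R_i$ varies by at most $M$ on $X$, and $B(x_0)\le e$. Hence
$$F(x_0)-F(x)\le2M^5-B(x)\qquad\text{for all }x\in X.\tag{2}$$
So every $x$ with $F(x)\le F(x_0)$ has $B(x)\le2M^5$ and lies in $X'$. This includes a minimizer $x^\circ$ of $F$ on $X$.

Write $\omega_i=\psi_i'(R_i(x))$. Let $x,x'\in X'$ and $\Delta=R_i(x')-R_i(x)$. Since $|\Delta|=O(\lambda)\le\beta$, the lower bound on the slopes of $\ln\psi_i'$ gives
$$\psi_i(R_i(x'))-\psi_i(R_i(x))\ \ge\ \omega_i(\Delta-\Delta^2/\beta)\ \ge\ -O(\lambda)\,\omega_i .\tag{3}$$
By Lemma 8(e) we have $\Delta^2/\beta\le D/2$. Lemma 8(d) then gives
$$\psi_i(R_i(x'))-\psi_i(R_i(x))\ \ge\ \omega_i\Big(\nabla R_i(x)\cdot(x'-x)+\frac\gamma{12}\sum_j\pi_{ij}\varphi(\rho_j)\Big).\tag{4}$$

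**The iteration.** Put $\kappa=\lambda^2$ and $h=\lambda^{-4}$. At the current point $x$, compute
$$a_j=\sum_{i\text{ packing}}\omega_i\pi_{ij},\qquad c_j=\sum_{i\text{ covering}}\omega_i\pi_{ij},\qquad d_j=a_j+c_j,$$
$$g_j=x_j\,\partial_jF(x)=\ell_jx_j+a_j-c_j .$$
Call $t$ *admissible* for $j$ if $|t|\le h$ and $x_j(1+t)\in[1/M,1]$. Let $t_j$ maximize $-g_jt-\frac\kappa2d_jt^2$ over admissible $t$, and let $\Gamma_j$ be the maximum value. The next point $x^+$ has coordinates $x_j(1+t_j)$. We start from $x_0$.

Along the segment from $x\in X'$ to $x^+$, each $R_i$ changes by $O(\lambda h)$. So each $\pi_{ij}$ and each $\omega_i$ changes by at most a factor of $2$. We also have $\psi_i''\le\psi_i'$ almost everywhere. By Lemma 8(a,b) and Cauchy–Schwarz, the second derivative of $\psi_i\circ R_i$ along the segment is at most $O(\lambda)\,\omega_i\sum_j\pi_{ij}t_j^2$. Therefore
$$F(x)-F(x^+)\ \ge\ \sum_j\Gamma_j\ \ge\ \frac\kappa2\sum_jd_jt_j^2 .\tag{5}$$
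The second inequality holds by strong concavity, because $t=0$ is admissible. In particular $F$ never increases, so by (2) all iterates lie in $X'$.

A single step may make little progress, since a tiny coordinate may need to grow by a large factor. We show that a block of steps always makes progress.

**Lemma 11.** Let $\tau=\lceil2\lambda^5\rceil$. Let $x^0,\dots,x^{\tau+1}$ be any consecutive iterates, and put $J=F(x^0)-F(x^{\tau+1})$. Then
$$F(x^\tau)-F(x^\circ)\le O(\lambda^{10})\,J .$$

*Proof.* A superscript $s$ marks a quantity evaluated at $x^s$. Call row $i$ *stable* if $R_i^0,\dots,R_i^\tau$ lie in an interval of length $\lambda^{-2}$. Put
$$\bar\omega_i=\max_{0\le s\le\tau}\omega_i^s,\qquad Y=\sum_{i\text{ unstable}}\bar\omega_i .$$

*Step 1: the unstable rows have little weight.* By Cauchy–Schwarz,
$$(R_i^{s+1}-R_i^s)^2\le O(\lambda)\sum_j\pi_{ij}^s(t_j^s)^2 .$$
Together with (5), this gives
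$$\sum_{s<\tau}\sum_i\omega_i^s(R_i^{s+1}-R_i^s)^2\le J .\tag{6}$$

Let row $i$ be unstable, and let $\bar\omega_i$ be attained at time $s_0$. Let $s_1\in\{0,\dots,\tau\}$ be a time nearest to $s_0$ with $|R_i^{s_1}-R_i^{s_0}|>\lambda^{-2}/2$. At all times from $s_0$ to $s_1$, the value of $R_i$ is within $1$ of $R_i^{s_0}$, so $\omega_i^s\ge\bar\omega_i/e$. By Cauchy–Schwarz, row $i$ contributes at least $\bar\omega_i\lambda^{-4}/(4e\tau)$ to (6). Hence
$$Y\le O(\lambda^9)\,J .$$

*Step 2: splitting the gap over the coordinates.* From now on, quantities without a superscript are evaluated at $x=x^\tau$. Put $\rho_j=x_j^\circ/x_j$.

Let $u_j$ be the contribution of the unstable covering rows to $c_j$. Then $\sum_ju_j\le Y$. Put $g_j'=g_j+u_j$ and $d_j'=d_j-u_j$. Apply (3) to the unstable covering rows, and (4) to all other rows, with $x'=x^\circ$. This gives
$$F(x)-F(x^\circ)\le O(\lambda)Y+\sum_jQ_j,\qquad Q_j:=-g_j'(\rho_j-1)-\frac\gamma{12}d_j'\,\varphi(\rho_j).$$

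*Step 3: coordinates with $\rho_j\le2$.* Here $|\rho_j-1|\le1$ and $(\rho_j-1)^2/3\le\varphi(\rho_j)\le1$. So
$$Q_j\le-g_j(\rho_j-1)-\frac\gamma{36}d_j(\rho_j-1)^2+2u_j .$$
The step $t=h(\rho_j-1)$ is admissible, and $\kappa h/2\le\gamma/36$. Hence $Q_j\le\Gamma_j/h+2u_j$. By (5), these coordinates contribute at most $\lambda^4J+2Y$ in total.

*Step 4: coordinates with $\rho_j>2$.* Here $\varphi(\rho_j)\ge(\rho_j-1)/3$, so
$$Q_j\le(\rho_j-1)\Big(-g_j'-\frac\gamma{36}d_j'\Big).\tag{7}$$

Since $(1+h)^\tau>M$, some step $s<\tau$ has $t_j^s\ne h$. Take the last such $s$. Then $x_j\ge(1-h)x_j^s$. Because $x_j<1/2$, the value $t=h$ was admissible at step $s$. It was not optimal, so $-g_j^s<\kappa h\,d_j^s$. Equivalently,
$$-\ell_j<(1+\lambda^{-2})\frac{a_j^s}{x_j^s}-(1-\lambda^{-2})\frac{c_j^s}{x_j^s}.\tag{8}$$

Put $\bar a_j=\sum_{i\text{ unstable packing}}\bar\omega_iP_{ij}$. For a stable row, $\omega_i$ and $e^{R_i}$ change by a factor $1+O(\lambda^{-2})$ between times $s$ and $\tau$. Using this and $x_j^s\le x_j/(1-h)$, we get
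$$\frac{a_j^s}{x_j^s}=(1+\gamma)\sum_{i\text{ packing}}\omega_i^sP_{ij}(x_j^s)^\gamma\ \le\ (1+O(\lambda^{-2}))\frac{a_j}{x_j}+(1+\gamma)\bar a_j,$$
$$\frac{c_j^s}{x_j^s}=(1-\gamma)\sum_{i\text{ covering}}\omega_i^se^{R_i^s}C_{ij}(x_j^s)^{-\gamma}\ \ge\ (1-O(\lambda^{-2}))\frac{c_j-u_j}{x_j}.$$
Substituting into (8) and multiplying by $x_j$ gives
$$-g_j'\le O(\lambda^{-2})\,d_j'+2\bar a_jx_j .$$
Since $\gamma=1/\lambda$, inequality (7) now gives $Q_j\le2\bar a_jx_j^\circ$. As $x^\circ\in X'$, these coordinates contribute at most
$$2\sum_{i\text{ unstable packing}}\bar\omega_i\,P_ix^\circ\le O(\lambda)Y .$$

Altogether, $F(x)-F(x^\circ)\le\lambda^4J+O(\lambda)Y\le O(\lambda^{10})J$. ∎

**Finishing the proof.** By Lemma 11, each block of $\tau+1$ iterations multiplies the gap $F(x)-F(x^\circ)$ by at most $1-\Omega(\lambda^{-10})$. By (2), the initial gap is at most $2M^5$. After $O(\lambda^{16})$ iterations the gap is at most $M^{-14}$. By (5), we then have $\sum_j\Gamma_j\le M^{-14}$.

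Let $x'\in X$. The steps $t_j=M^{-11}(x_j'/x_j-1)$ are admissible. Also
$$\sum_jd_j\le O(\lambda)(m+B(x))=O(\lambda M^5).$$
Therefore
$$M^{-14}\ \ge\ \sum_j\Gamma_j\ \ge\ -M^{-11}\langle\nabla F(x),x'-x\rangle-\frac\kappa2M^{-20}\sum_jd_j .$$
The last term has absolute value at most $M^{-14}$. Hence $\langle\nabla F(x),x'-x\rangle\ge-2M^{-3}\ge-M^{-2}$. This proves Proposition 9. ∎

## 6. Concluding remarks

Theorem 1 cannot extend to fully dynamic updates unless the OMv conjecture [HKNS15] fails. Given an $n\times n$ Boolean matrix $A$, take the packing rows $x_i+x'_j\le1$ for $A_{ij}=1$, and the covering rows $x_i\ge u_i$ and $x_j'\ge v_j$. For Boolean vectors $u$ and $v$, this LP is feasible if $u^\top Av=0$, and it has no $\varepsilon$-solution otherwise. Each query $(u,v)$ needs only $2n$ updates.

We do not resolve the question of [BBKS26] on constant-factor approximation for fully dynamic load balancing. We have also not tried to reduce the large power of the logarithm in Theorem 5.
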